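\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand\mc{\mathcal}
\newcommand\mf{\mathfrak}
\newcommand\mb{\mathbb}
\newcommand\M{\mathfrak{M}}
\newcommand\N{\mathfrak{N}}
\newcommand\Hdg{\mathrm{Hdg}}
\newcommand\DT{\mathcal{DT}}
\newcommand\IC{\mathrm{IC}}
\newcommand\VW{\mathsf{VW}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Perf{Perf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Higgs sheaves on the blown-up surface]{Higgs sheaves on the blown-up surface: the affine action and the monopole branch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
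Jiang, Li and Zhao realized the blow-up formula for instantons by an action of affine $\mathrm{gl}_r$, and asked for a counterpart on the monopole branch of Vafa--Witten theory. We construct the action for the whole moduli stack of slope semistable Higgs sheaves, on every smooth projective surface and for every rank and first Chern class. It is defined on a virtual version of Hodge cohomology, on vanishing cycle cohomology, and on the Grothendieck groups and Hochschild homology of Donaldson--Thomas categories. For coprime rank and degree, taking characters proves the blow-up formula for the full refined Vafa--Witten invariants in every rank.

The main tool is a decomposition, obtained from Hodge modules, on the cotangent stack of the moduli of perfect complexes.
\end{abstract}
\maketitle

\section{Introduction}
Vafa and Witten \cite{VW} predicted that blowing up a point multiplies their partition function by a level one affine character. Jiang--Li--Zhao \cite{JLZ} produced the corresponding representation from moduli spaces of stable sheaves. On a general surface these spaces give only part of the partition function. In this paper we construct the representation on the moduli of Higgs sheaves, which gives all of it.

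\subsection{S-duality and the monopole branch}
Let $(S,H)$ be a smooth polarized complex projective surface. Let $p\colon\hat S\to S$ be the blow-up at a point $o$, with exceptional curve $C$, and put $U=S\setminus\{o\}=\hat S\setminus C$. A \textbf{Higgs sheaf} is a torsion-free sheaf $F$ with a morphism $\phi\colon F\to F\otimes K_S$. Tanaka--Thomas \cite{TT} defined Vafa--Witten invariants by virtual localization on the moduli space of stable trace-free Higgs sheaves with fixed determinant, for the $\mb G_m$-action scaling $\phi$. Thomas \cite{Th} refined them to rational functions $\VW(t)\in\mb Q(t^{1/2})$. The fixed points with $\phi=0$ form the \textbf{instanton branch}, and the others form the \textbf{monopole branch}. The latter is empty if
\begin{equation}\label{eq:vanishing}
K_S\cong\mc O_S\quad\text{or}\quad K_S\cdot H<0 .
\end{equation}

The main theorem of \cite{JLZ} concerns the instanton branch. It assumes $\gcd(r,c_1\cdot H)=1$ and, except for Grothendieck groups, also \eqref{eq:vanishing}. The monopole branch is raised as an open question in the introduction of that paper.

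\subsection{The main results}\label{sec:results}
Fix $r\geq1$ and $c_1\in\mathrm{NS}(S)$. Let $(B,\mc L)$ be either a point with a line bundle of class $c_1$, or $\mathrm{Pic}^{c_1}(S)$ with a Poincar\'e bundle. The first choice is the $\mathrm{SU}(r)$ theory and the second is the setting of \cite{JLZ}. An object of \textbf{type $n$} on $S$, respectively of \textbf{type $(l,n)$} on $\hat S$, is a perfect complex $F$, respectively $E$, of rank $r$, together with a point $b\in B$ and an isomorphism of determinants, as follows:
\[
\det F\cong\mc L_b,\ \ c_2(F)=n;\qquad
\det E\cong p^*\mc L_b(lC),\ \ c_2(E)=n-\tfrac{l(l+1)}2 .
\]

For a quasi-smooth derived stack $\M$, put $T^*[-1]\M=\Spec_{\M}\Sym(\mb T_{\M}[1])$, with $\mb T_{\M}[1]$ in weight $1$. When $\M$ parametrizes torsion-free sheaves of a given type, the points of $T^*[-1]\M$ are the trace-free Higgs sheaves. We write
\[
\N(n)\quad\text{and}\quad\hat\N(l,n)
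\]
for the open substacks of Higgs sheaves that are slope semistable for $H$ on $S$ and for $p^*H$ on $\hat S$. One may read ``stable'' for ``semistable'' in this definition; the statements and proofs do not change.

Let $\M$ be quasi-compact and quasi-smooth of virtual dimension $v$, and let $\N\subset T^*[-1]\M$ be open and conical. We let $\mb H(\N)$ be any of the following.
\begin{enumerate}
\item \textbf{Virtual Hodge cohomology.} Let $K^{1/2}$ be the pull-back of $\det\mb L_{\M}$, placed in weight $-v/2$. It is a square root of $\det\mb L_{\N}$. We define $\Hdg^{a,b}(\N)$ as the weight $-a$ part of the coherent cohomology $H^{a+b}(\N,K^{1/2})$ of the derived stack $\N$. For a smooth variety $\M$ we have
\[
\Hdg^{a,b}(T^*[-1]\M)=H^{b+v/2}(\M,\Omega^{a+v/2}).
\]
\item \textbf{Vanishing cycle cohomology} $H^*(\N,\varphi_{\M})$. Here $\varphi_{\M}$ is the Donaldson--Thomas perverse sheaf \cite{BBDJS,BBBJ} on $T^*[-1]\M$, with rational coefficients and the canonical orientation \cite{Ki}.
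\item \textbf{The Grothendieck group or the Hochschild homology} of Toda's category $\DT(\N)$ \cite{To2}. This is the dg quotient of $\mathrm D^b_{\mathrm{coh}}(\M)$ by the objects whose singular support does not meet $\N$.
\end{enumerate}
For $a\in\frac12\mb Z$, the twist $\langle a\rangle$ raises the bidegree by $(a,a)$ in (1), raises the degree by $2a$ in (2), and does nothing in (3).

Let $[r]=\{0,\dots,r-1\}$. Put $\rho_i=i-\frac{r-1}2$, and $\rho(I)=\sum_{i\in I}\rho_i$ for $I\subset[r]$. A \textbf{Maya diagram} $\mf I=(I_m)_{m\in\mb Z}$ is a sequence of subsets of $[r]$ with $I_m=[r]$ for $m\ll0$ and $I_m=\emptyset$ for $m\gg0$. Set
\begin{gather*}
c(\mf I)=\sum_{m>0}|I_m|-\sum_{m\leq0}(r-|I_m|),\qquad \rho(\mf I)=\sum_m\rho(I_m),\\
w(\mf I)=\sum_{m>0}m|I_m|-\sum_{m\leq0}m(r-|I_m|)\geq0 .
\end{gather*}
The Fermionic Fock space $\mf F(r)$ is the free abelian group on symbols $v_{\mf I}$. The span $\mf F(r)_l$ of those with $c(\mf I)=l$ is the basic representation of $\hat{\mathrm{gl}}_r$ of charge $l$.

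\begin{theorem}\label{thm:A}
Let $S,H,r,c_1$ be arbitrary, and let $\mb H$ be any of the theories above. For each $l\in\mb Z$ there are an action of $\hat{\mathrm{gl}}_r$ on $\bigoplus_n\mb H(\hat\N(l,n))$ and an isomorphism of representations
\[
\bigoplus_{n\in\mb Z}\mb H(\hat\N(l,n))\cong\mf F(r)_l\otimes\bigoplus_{n\in\mb Z}\mb H(\N(n)).
\]
It restricts to graded isomorphisms
\begin{equation}\label{eq:graded}
\mb H(\hat\N(l,n))\cong\bigoplus_{c(\mf I)=l}\mb H\big(\N(n-w(\mf I))\big)\langle\rho(\mf I)\rangle .
\end{equation}
Moreover, $\DT(\hat\N(l,n))$ has a semiorthogonal decomposition into the categories $\DT(\N(n-w(\mf I)))$ with $c(\mf I)=l$.
\end{theorem}

Suppose that \eqref{eq:vanishing} holds, $\gcd(r,c_1\cdot H)=1$ and $B=\mathrm{Pic}^{c_1}(S)$. Then all our Higgs fields vanish, and the underlying sheaves form $\mu_r$-gerbes over the smooth moduli spaces of \cite{JLZ}. The case $\mb H=\Hdg$ therefore becomes the Hodge cohomology statement of \cite[Theorem 1.1]{JLZ}. On a general surface, the character of $\Hdg$ is the refined Vafa--Witten invariant, and we obtain the formula predicted by Vafa and Witten.

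\begin{theorem}\label{thm:B}
Let $S$ and $r$ be arbitrary, let $B$ be a point, and assume $\gcd(r,c_1\cdot H)=1$. Let $\VW_n(t)$ be the refined invariant of type $n$ of $(S,H)$. Let $\widehat\VW_{l,n}(t)$ be that of type $(l,n)$ of $(\hat S,p^*H-\epsilon C)$, where $\epsilon>0$ is small in terms of $(l,n)$. Then
\[
\sum_n\widehat\VW_{l,n}(t)q^n=\frac{(-1)^{(r-1)l}\,\Theta_l(q,t)}{\prod_{m\geq1}(1-q^m)^r}\sum_n\VW_n(t)q^n,
\]
where
\[
\Theta_l(q,t)=\sum_{k\in\mb Z^r,\ \sum k_i=l}q^{\sum k_i(k_i+1)/2}\,t^{\sum\rho_ik_i}.
\]
\end{theorem}

Setting $t=1$ gives the formula for the invariants of \cite{TT}.

We mention three limits of these results. Chow groups are not treated. For strictly semistable classes Theorem \ref{thm:A} holds, but we do not compare it with the numerical invariants defined by Joyce--Song pairs. Finally, our operators are built from wall-crossing isomorphisms, as in \cite{JLZ}, but in theories (1) and (2) these involve a choice of splitting. We do not claim that they equal the operators of \cite{JLZ} under \eqref{eq:vanishing}.

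\subsection{The difficulties and an outline of the proof}
The proof in \cite{JLZ} uses Grassmannians over the moduli of sheaves on $S$. Since $K_{\hat S}=p^*K_S(C)$, a Higgs field on $E$ induces only a map $p_*E\to p_*(E(C))\otimes K_S$. So push-forward does not send Higgs sheaves to Higgs sheaves. In addition, the sheaf underlying a stable Higgs sheaf can be unstable, and the moduli spaces are neither smooth nor compact. We proceed as follows.

\medskip\noindent\textbf{Step 1. Unstable perverse sheaves.}
We extend the chain of Nakajima--Yoshioka moduli spaces to derived stacks containing unstable sheaves. Each wall is pulled back from derived Grassmannians over one smooth stack $\mc P$ of perfect complexes.

\medskip\noindent\textbf{Step 2. A common base.}
The Higgs moduli on both sides of a wall map properly to a conormal stack $\Lambda$, by base change from maps to $T^*\mc P$. A point of $\Lambda$ remembers the Higgs sheaf on $U$, so semistability is a condition on $\Lambda$.

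\medskip\noindent\textbf{Step 3. A universal decomposition.}
We decompose the direct images of the Grassmannians over $\mc P$ as Hodge modules. The associated graded objects give a decomposition on $T^*\mc P$, and hence the wall-crossing for $\Hdg$. Vanishing cycles and singular supports give it for the other theories.

\medskip\noindent\textbf{Step 4. Fermions.}
Each wall contributes one exterior algebra on $r$ generators. As in \cite{JLZ}, these assemble into $\mf F(r)$.

\subsection{Comparison with earlier work}
The closest work is \cite{JLZ}, from which we take the algebraic framework of Step 4. The perverse moduli spaces and their Grassmannian descriptions, over the stable locus, are due to Nakajima--Yoshioka \cite{NY}; see also \cite{KT}. Jiang decomposed the Chow groups of such Grassmannians \cite{J1}, and Toda \cite{To3} and Jiang \cite{J2} their derived categories. Koseki \cite{Ko} applied this to smooth moduli on blow-ups, and Jiang--Zong \cite{JZ} study Clifford relations for correspondences between derived Grassmannians.

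On the numerical side, Kuhn--Leigh--Tanaka \cite{KLT} proved Theorem \ref{thm:B} for the instanton contribution. For $p_g(S)>0$, Arbesfeld--Kool--Laarakker \cite{AKL} proved the blow-up relations for the vertical contribution, where all eigensheaves have rank one. With a vanishing theorem of \cite{Th}, these results account for the whole partition function when $r$ is prime and $p_g(S)>0$. Theorem \ref{thm:B} includes all fixed components, for all $r$ and $S$. Together with \cite{KLT}, it shows that the monopole contribution satisfies the same formula by itself. A general wall-crossing theory for refined invariants is given in \cite{KLTh}; we do not use it.

Toda \cite{To1} related the blow-up to a flop of threefolds, and deduced a numerical blow-up formula for Donaldson--Thomas type invariants of $K_S$ defined by Euler characteristics. Our stack $\Lambda$ plays the role of the moduli of sheaves on the contracted threefold. The passage to shifted cotangent stacks of Grassmannians comes from \cite{To3}. The twist by $K^{1/2}$ comes from \cite{NO}, and applying vanishing cycles to a decomposition theorem is the method of \cite{DM}. Hodge modules are also used in \cite{AKL}, for a wall-crossing of framed sheaves.

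\subsection{Organization and notation}
Steps 1 and 2 occupy \S\ref{sec:perverse} and \S\ref{sec:conormal}, Step 3 occupies \S\ref{sec:hodge} and \S\ref{sec:wall}, and the main theorems are proved in \S\ref{sec:main}. Stacks, fibre products and functors are derived, and perverse sheaves live on classical truncations. Tor-amplitude $[0,1]$ means cohomological degrees $-1$ and $0$. We write $F_o$ for the derived fibre of $F$ at $o$. The stack of perfect complexes has tangent complex $\mathrm{RHom}(E,E)[1]$ at $E$, compatibly with exact functors \cite{TV}.

\section{Perverse Higgs sheaves on the blow-up}\label{sec:perverse}
In this section we construct the chain of stacks joining $\N$ to $\hat\N$.

\subsection{Boundedness}
Since $\mathrm{Pic}(U)=\mathrm{Pic}(S)$, sheaves on $U$ have $H$-slopes. Slope semistability, for $H$ on $S$ or for $p^*H$ on $\hat S$, depends only on the restriction to $U$.

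Let $(F,\phi)$ be semistable. No proper step $F_i$ of the Harder--Narasimhan filtration of $F$ is $\phi$-invariant, so $\Hom(F_i,F/F_i\otimes K_S)\neq0$. Consecutive slopes thus differ by at most $K_S\cdot H$, and
\begin{equation}\label{eq:bound}
\mu_{\max}(F)-\mu_{\min}(F)\leq\kappa:=(r-1)\max(K_S\cdot H,0).
\end{equation}
For a filtration with factors $G_i$ of ranks $r_i>0$, the discriminant $\Delta=2rc_2-(r-1)c_1^2$ satisfies
\begin{equation}\label{eq:disc}
\frac{\Delta(F)}r=\sum_i\frac{\Delta(G_i)}{r_i}-\frac1r\sum_{i<j}r_ir_j\Big(\frac{c_1(G_i)}{r_i}-\frac{c_1(G_j)}{r_j}\Big)^2 .
\end{equation}
By Bogomolov's inequality and the Hodge index theorem, \eqref{eq:bound} therefore implies
\begin{equation}\label{eq:bog}
\Delta(F)\geq-r^2\kappa^2/H^2 .
\end{equation}

Let $\M(n)$ and $\hat\M(l,n)$ be the stacks of torsion-free sheaves of types $n$ and $(l,n)$ whose restrictions to $U$ satisfy \eqref{eq:bound}. Their shifted cotangent stacks contain $\N(n)$ and $\hat\N(l,n)$. The stack $\M(n)$ is quasi-smooth, and it is quasi-compact by \cite[Theorem 3.3.7]{HL}. By \eqref{eq:bog} there is an integer $n_{\min}$ with $\M(n)=\emptyset$ for $n<n_{\min}$.

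\subsection{The two Grassmannians}
Let $\mc P$ be the stack of perfect complexes of Tor-amplitude $[0,1]$ and rank $r$. It is a smooth higher Artin stack. A \textbf{chart} is a variety with a smooth morphism to $\mc P$. The charts $\mb A_b=\Hom(\mb C^b,\mb C^{b+r})$ cover $\mc P$. The assignment $F\mapsto F_o$ defines a morphism $u\colon\M(n)\to\mc P$.

In the stack of exact triangles $W\to\mc E\to Q$ with $\mc E\in\mc P$, consider two open substacks:
\begin{itemize}
\item $\mc Y_+^d$, where $Q$ is a vector bundle of rank $d$ and $H^0(\mc E)\to Q$ is onto;
\item $\mc Y_-^e$, where $W=K[1]$ for a vector bundle $K$ of rank $e$, and $K\to H^{-1}(\mc E)$ is injective at every point.
\end{itemize}
These are the derived Grassmannians $\mathrm{Gr}_{\mc P}(\mc E,d)$ and $\mathrm{Gr}_{\mc P}(\mc E^\vee[1],e)$ of \cite{J2}, and they are empty for negative $d,e$. They are projective over $\mc P$. They are smooth, because over $\mb A_b$ they are vector bundles on ordinary Grassmannians.

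Let $\M^m(l,n)$ be the stack of perfect complexes $E$ of type $(l,n)$ such that $p_*E(-mC)$ and $p_*E((1-m)C)$ are torsion-free sheaves satisfying \eqref{eq:bound}. Tensoring with $\mc O(-C)$ gives $\M^m(l,n)\simeq\M^{m-1}(l-r,n-l)$. Hence, for all $m\in\mb Z$,
\begin{equation}\label{eq:twist}
\M^m(l,n)\simeq\M^0\big(l-mr,\ n-ml+\tfrac{m(m-1)}2r\big).
\end{equation}

\begin{proposition}\label{prop:gr}
The functor $p_*$ induces equivalences of derived stacks
\[
\M^0(l,n)\simeq\M(n-l)\times_{\mc P}\mc Y_-^{-l},\qquad
\M^1(l,n)\simeq\M(n-l)\times_{\mc P}\mc Y_+^{r-l}.
\]
In particular $\M^0(0,n)\simeq\M(n)$. Moreover, $\M^0(l,n)=\emptyset$ if $l>0$ or $n<n_{\min}$.
\end{proposition}
\begin{proof}
Orlov's decomposition $\Perf(\hat S)=\langle\mc O_C(-1),p^*\Perf(S)\rangle$ \cite{Or} persists over any derived affine base. It shows that giving $E$ is the same as giving $F=p_*E$, a perfect complex $W$ on the base, and the first map of a triangle
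\begin{equation}\label{eq:orlov}
\mc O_C(-1)\otimes W[-1]\xrightarrow{\ \alpha\ }p^*F\to E .
\end{equation}
We have $\mathrm{RHom}(\mc O_C(-1),-)[1]=\mathrm R\Gamma(C,-|_C)$. So $\alpha$ is the same as a map $W\to F_o$, and the cone of that map is $Q=\mathrm R\Gamma(C,E|_C)$. This gives an equivalence of categories, valid in families,
\begin{equation}\label{eq:square}
\Perf(\hat S)\simeq\Perf(S)\times_{\Perf(o)}\{W\to\mc E\to Q\}.
\end{equation}
By \eqref{eq:orlov} and the sequence $\mc O\to\mc O(C)\to\mc O_C(-1)$, we have $\det E\cong p^*\det F\otimes\mc O(lC)$ in families, with $l=\operatorname{rank}W$. So the determinant data on the two sides correspond. Riemann--Roch gives $c_2(p_*E)=n-l$ and $c_2(p_*E(C))=n$.

It remains to compare open conditions, which we may do on closed points. Let $F$ be a torsion-free sheaf. There are triangles
\[
p_*E(-C)\to F\to\mb C_o\otimes Q,\qquad F\to p_*E(C)\to\mb C_o\otimes W[-1].
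\]
The second comes from applying $p_*(-\otimes\mc O(C))$, the left adjoint of $p^*$, to \eqref{eq:orlov}. A map of torsion-free sheaves that is invertible on $U$ is injective. So $p_*E(-C)$ is a torsion-free sheaf exactly when $Q$ is a vector space and $H^0(F_o)\to Q$ is onto.

For the same reason, $p_*E(C)$ can be a torsion-free sheaf only if $W=K[1]$ for a vector space $K$. It is then the extension classified by the map
\[
K\to H^{-1}(F_o)=\Hom(\mc O_C(-1),p^*F)=\Ext^1(\mb C_o,F),
\]
and it is torsion-free exactly when this map is injective. The last assertion follows because $\dim K=-l$ and $c_2(p_*E(C))=n$.
\end{proof}

In particular every $\M^m(l,n)$ is quasi-compact and quasi-smooth.

\begin{proposition}\label{prop:limit}
If $m\geq\max(n-n_{\min},0)$, then $\M^m(l,n)=\hat\M(l,n)$, and $\M^m(l-s,n-(m+1)s)=\emptyset$ for all $s\geq1$.
\end{proposition}
\begin{proof}
Write $\tau(F)=\dim H^{-1}(F_o)=\dim H^0(F_o)-r$. For $F\in\M(n')$, the universal extension $0\to F\to F'\to\mb C_o^{\tau(F)}\to0$ is torsion-free. It lies in $\M(n'-\tau(F))$, and $\tau(F')\geq\tau(F)-r$. Repeating this $m+1$ times gives
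\begin{equation}\label{eq:tau}
n'-\sum_{k=0}^m(\tau(F)-kr)\geq n_{\min}.
\end{equation}
Take $n'=n-(m+1)l+\frac{m(m+1)}2r$ and $e=mr-l$. If $\tau(F)\geq e+1$, the left side of \eqref{eq:tau} is at most $n-m-1$, which is impossible. So $\tau\leq e$ on $\M(n')$.

After tensoring with $\mc O(-mC)$, Proposition \ref{prop:gr} gives
\begin{gather*}
\M^m(l-s,n-(m+1)s)\simeq\M(n')\times_{\mc P}\mc Y_-^{e+s},\\
\M^{m+1}(l,n)\simeq\M(n')\times_{\mc P}\mc Y_+^{e+r}.
\end{gather*}
The first stack is empty for $s\geq1$. For $s=0$, both conditions say that $\tau(F)=e$ and that $W\to F_o\to Q$ is the truncation triangle. Thus $\M^m(l,n)$ is independent of $m$ in the stated range.

Finally, $-C$ is $p$-ample. So $p_*E(-mC)$ is a torsion-free sheaf for all large $m$ if and only if $E$ is a torsion-free sheaf.
\end{proof}

\subsection{Higgs fields}
The obstruction space of $\M^m(l,n)$ at $E$ is the trace-free part $\Ext^2(E,E)_0$. By Serre duality, a point of $T^*[-1]\M^m(l,n)$ is a pair $(E,\phi)$ with $\phi\colon E\to E\otimes K_{\hat S}$ trace-free. Let $\N^m(l,n)$ be the locus where $(E,\phi)|_U$ is semistable.

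This locus is conical and open. To see openness, reduce to $m=0$ and choose a curve $D\ni o$. Then $K_{\hat S}\subset p^*K_S(D)$, so a family of pairs pushes forward to a flat family of torsion-free sheaves $F$ with maps $F\to F\otimes K_S(D)$. Slope (semi)stability is open in such a family by the proof of \cite[Proposition 2.3.1]{HL}, since invariance is a closed condition on the Quot scheme.

The equivalences \eqref{eq:twist} and Proposition \ref{prop:limit} now hold with $\N$ in place of $\M$.

\section{The conormal stack and stability}\label{sec:conormal}
In this section we find a common base for the two sides of a wall. Fix $(l,n)$ and put
\[
\M=\M(n-l),\quad d=r-l,\quad\mc Y_+=\mc Y_+^d,\quad\mc Y_I=\mc Y_-^{d-r+|I|}\quad(I\subset[r]).
\]
Let $\pi\colon\mc Y\to\mc P$ be one of these Grassmannians, and put $\M_{\mc Y}=\M\times_{\mc P}\mc Y$. By Proposition \ref{prop:gr}, this stack is $\M^1(l,n)$ or $\M^0(l-|I|,n-|I|)$. Write $\N_{\mc Y}\subset T^*[-1]\M_{\mc Y}$ for the semistable locus. Subscripts $+$ and $I$ will indicate the choice of $\mc Y$.

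The relative tangent complexes of $u\colon\M\to\mc P$ and of $\pi$ lie in degrees $\leq1$. So we can form the conormal stacks
\[
\Lambda=\Spec_{\M}\Sym(\mb T_u[1]),\qquad\Lambda_{\mc Y}=\Spec_{\mc Y}\Sym(\mb T_\pi[1]).
\]
Both map to $T^*\mc P=\Spec_{\mc P}\Sym\mb T_{\mc P}$. Call these maps $g$ and $\nu$.

\begin{lemma}\label{lem:cartesian}
There is a $\mb G_m$-equivariant equivalence $T^*[-1]\M_{\mc Y}\simeq\Lambda\times_{T^*\mc P}\Lambda_{\mc Y}$. The map $\nu$, and hence the projection $\psi\colon T^*[-1]\M_{\mc Y}\to\Lambda$, is proper.
\end{lemma}
\begin{proof}
On $\M_{\mc Y}$, the complex $\mb T_{\M_{\mc Y}}[1]$ is the cone of $\mb T_{\M}\oplus\mb T_{\mc Y}\to\mb T_{\mc P}$. It is therefore the pushout of $\mb T_u[1]\leftarrow\mb T_{\mc P}\to\mb T_\pi[1]$, and $\Sym$ turns pushouts into tensor products. As $\mc Y$ is smooth, $\pi^*\mb T_{\mc P}\to\mb T_\pi[1]$ is surjective on $\mc H^0$. So $\Lambda_{\mc Y}$ is closed in $\mc Y\times_{\mc P}T^*\mc P$.
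\end{proof}

\begin{lemma}\label{lem:germ}
The Higgs sheaf $(E,\phi)|_U$ is determined up to isomorphism by the point $\psi(E,\phi)\in\Lambda$, independently of $\mc Y$.
\end{lemma}
\begin{proof}
The point $\psi(E,\phi)$ consists of $F=p_*E$, which determines $E|_U$, and of the composite
\[
H^1(\mb T_u|_F)\xrightarrow{\ \beta\ }H^1(\mb T_{\M_{\mc Y}}|_E)=\Ext^2(E,E)_0\xrightarrow{\ \phi\ }\mb C .
\]
The equivalence \eqref{eq:square} is compatible with restriction to open subsets of $S$. Taking endomorphisms therefore gives a Cartesian square of complexes of sheaves on $S$, with bottom row supported at $o$:
\[
\begin{array}{ccc}
p_*\mc{E}nd(E)&\longrightarrow&\mc{E}nd(F)\\
\downarrow&&\downarrow\\
\mathrm{REnd}(W\to F_o\to Q)&\longrightarrow&\mathrm{REnd}(F_o).
\end{array}
\]
Let $\mc A$ be the fibre of the right vertical map. It depends only on $F$, and the square gives a map $\mc A\to p_*\mc End(E)$ which is the identity on $U$. When the determinant data are forgotten, $\beta$ becomes $H^2$ of this map. Restoring them gives a map $H^1(\mb T_u|_F)\to H^2(S,\mc A)$, whose image is the kernel of the trace to $H^2(\mc O_S)$.

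Choose $x\in U$ at which $F$ is locally free, and a trace-free local cohomology class $\gamma\in H^2_x(\mc End(F)_0)$. Its image in $H^2(S,\mc A)$ has trace zero, so it has a lift $\tilde\gamma\in H^1(\mb T_u|_F)$, chosen without reference to $E$. Then $\beta(\tilde\gamma)$ is the image of $\gamma$ in $\Ext^2(E,E)$. Hence
\[
\langle\psi(E,\phi),\tilde\gamma\rangle=\mathrm{Res}_x\operatorname{tr}(\phi\gamma).
\]
By local duality these numbers determine the germ of $\phi$ at $x$. The germ determines $\phi|_U$, since $F$ is torsion-free.
\end{proof}

The map $\Ext^2(E,E)\to\Ext^2(F,F)$ also preserves the classes $\gamma$. So the equivalence $\M^0(0,n)\simeq\M(n)$ does not change Higgs fields on $U$, and
\begin{equation}\label{eq:vacuum}
\N^0(0,n)\simeq\N(n).
\end{equation}

\begin{corollary}\label{cor:open}
There is a conical open substack $\Lambda^\circ\subset\Lambda$ such that $\N_{\mc Y}=\psi^{-1}(\Lambda^\circ)$ for $\mc Y=\mc Y_+$ and for all $\mc Y=\mc Y_I$.
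\end{corollary}
\begin{proof}
Remove from $\Lambda$ the images of the complements of the finitely many $\N_{\mc Y}$. They are closed by Lemma \ref{lem:cartesian}. By Lemma \ref{lem:germ}, they do not meet the image of any $\N_{\mc Y}$.
\end{proof}

\section{Hodge modules and the universal Grassmannians}\label{sec:hodge}
This section does not involve the surface. We use two theorems.

First, let $\pi\colon Y\to X$ be a projective morphism of smooth varieties. By Saito \cite{Sa}, the direct image of the constant Hodge module is strict as a filtered $\mc D$-module. Its cohomology modules are pure and satisfy hard Lefschetz for a relatively ample class, and the decomposition theorem holds.

Second, let $G$ be a bounded object of a triangulated category with a $t$-structure. Suppose $\theta\colon G\to G[2]$ induces isomorphisms $\theta^i\colon\mc H^{-i}G\to\mc H^iG$ for all $i\geq0$. By Deligne \cite{De}, $G\cong\bigoplus_i\mc H^i(G)[-i]$. Here $\theta$ may also shift an auxiliary grading.

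\subsection{The decomposition on a chart}
Let $X$ be a chart, and let $Y_+,Y_I$ be the pull-backs of $\mc Y_+,\mc Y_I$. The locus $X_e$ where $\dim H^{-1}(\mc E)=e$ is smooth of codimension $e(e+r)$. Let $\IC_e$ be the intersection cohomology Hodge module of its closure, and $\IC_e=0$ for $e<0$. Put $e(I)=d-r+|I|$. The next statement is the Hodge module form of Jiang's formula \cite{J1}. We compute the multiplicities by intersection forms, as in \cite{dCM}.

\begin{proposition}\label{prop:IC}
We have $\pi_{I*}\mb Q^H[\dim Y_I]=\IC_{e(I)}$ and
\[
\mc H^i\big(\pi_{+*}\mb Q^H[\dim Y_+]\big)\cong\bigoplus_{2\rho(I)=i}\IC_{e(I)}(-a_I),
\]
where $a_I=\frac12(\dim Y_+-\dim Y_I)+\rho(I)$.
\end{proposition}
\begin{proof}
For $e=e(I)\geq0$, the map $\pi_I$ is an isomorphism over $X_e$. Over $X_k$ with $k>e$ its fibres have dimension $e(k-e)$. As $2e(k-e)<k(k+r)-e(e+r)$, it is small onto its image. This proves the first claim.

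The map $\pi_+$ is a Grassmann bundle over each $X_e$. So $G=\pi_{+*}\mb Q^H[\dim Y_+]$ is a sum of shifted intersection complexes of variations of Hodge structure on the strata. Fix $e$, and delete the smaller strata so that $j\colon X_e\to X$ is closed. Consider the map $j^!G\to j^*G$. It is an isomorphism on the summands supported on $X_e$. On the other summands it is zero on cohomology sheaves, by the support and cosupport conditions. Hence the variation on $X_e$ occurring in $\mc H^i(G)$ is the image of $j^!G\to j^*G$ on ordinary cohomology sheaves in degree $i-\dim X_e$.

Put $s=e+r-d$. If $s<0$, then $\pi_+^{-1}(X_e)$ is empty. Otherwise it is the bundle of $s$-dimensional subspaces $\mc S=\ker(H^0(\mc E)\to Q)$, where $H^0(\mc E)$ has rank $e+r$. Its normal bundle in $Y_+$ is $\Hom(H^{-1}(\mc E),\mc S)$. So at a point of $X_e$ our map is multiplication by $\pm c_s(\mc S^\vee)^e$ on the cohomology of the Grassmannian of $s$-planes in $\mb C^{e+r}$.

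This cohomology has a basis of Schur classes $s_\lambda(\mc S^\vee)$, with $\lambda$ in the $s\times(e+r-s)$ rectangle. Multiplication by $c_s(\mc S^\vee)^e$ adds $e$ columns. The image is thus zero for $s>r$. For $s\leq r$ it has a basis indexed by the $\lambda$ in the $s\times(r-s)$ rectangle. These classes are defined over all of $X_e$, so each spans a constant variation $\mb Q(-es-|\lambda|)$.

Since $\dim Y_+-\dim X_e=s(2e+r-s)$, the class indexed by $\lambda$ contributes to $i=2|\lambda|-s(r-s)$. Associate to $I=\{i_1<\dots<i_s\}\subset[r]$ the partition $\lambda=(i_s-s+1,\dots,i_2-1,i_1)$. Then $i=2\rho(I)$ and $es+|\lambda|=a_I$.
\end{proof}

\subsection{The decomposition on the cotangent stack}
For $\pi\colon\mc Y\to\mc P$ as above, put $\delta=\operatorname{rank}\mb T_\pi$ and
\[
\mc G_{\mc Y}=\nu_*(\det\mb L_\pi)=\pi_*\big(\det\mb L_\pi\otimes\Sym(\mb T_\pi[1])\big),
\]
with $\det\mb L_\pi$ in weight $-\delta/2$. This is a graded quasi-coherent complex on $T^*\mc P$. On such complexes, $\langle a\rangle$ raises the cohomological degree by $2a$ and lowers the weight by $a$.

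\begin{theorem}\label{thm:universal}
On $T^*\mc P$ there is a graded isomorphism
\[
\mc G_{\mc Y_+}\cong\bigoplus_{I\subset[r]}\mc G_{\mc Y_I}\langle\rho(I)\rangle .
\]
\end{theorem}
\begin{proof}
We first identify the cohomology sheaves and then split the complex.

On a chart $X$, the complex $\Sym^k(\mb T_\pi[1])$ is the Koszul complex with terms $\wedge^aT_Y\otimes\pi^*\Sym^{k-a}T_X$ in degree $-a$. After tensoring with $\det\mb L_\pi$, it is the $k$-th graded piece of the filtered Spencer complex which computes the direct image of the left $\mc D$-module $\mc O_Y$ \cite{La}. Let $\mc M^i_{\mc Y}$ be the $i$-th cohomology of that direct image. Strictness gives
\begin{equation}\label{eq:gr}
\mc H^i(\mc G_{\mc Y})|_X=\mathrm{gr}\,\mc M^i_{\mc Y}
\end{equation}
as modules over $\Sym T_X$. Here our index $k$ is Saito's index $k-\dim Y$ for right modules. These constructions commute with smooth base change. So $\mc M^i_{\mc Y}$ is a filtered $\mc D$-module on $\mc P$, and \eqref{eq:gr} holds on $\mc P$. In particular, $\mc G_{\mc Y_I}$ is concentrated in degree $0$ and $\mc G_{\mc Y_+}$ is bounded.

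The multiplicity local systems of Proposition \ref{prop:IC} descend to the strata of $\mc P$. The $e$-th stratum is the classifying stack of $\mathrm{Aut}(\mb C^e[1]\oplus\mb C^{e+r})$. This group stack is connected, so the local systems are constant. Choosing bases and taking intermediate extensions gives
\[
\mc M^i_{\mc Y_+}\cong\bigoplus_{2\rho(I)=i}\mc M^0_{\mc Y_I}
\]
as $\mc D$-modules on $\mc P$. On $\mb A_b$, where the strata are connected, this differs from the isomorphism of Proposition \ref{prop:IC} by constant matrices. These only mix summands with the same support, and hence the same Tate twist. The isomorphism is therefore filtered, with our index $k$ on the left matching $k'=k+a_I-\delta_++\delta_I$ on the $I$-th summand. Since $k-\delta_+/2=k'-\delta_I/2-\rho(I)$, we obtain
\begin{equation}\label{eq:heart}
\mc H^i(\mc G_{\mc Y_+})[-i]\cong\bigoplus_{2\rho(I)=i}\mc G_{\mc Y_I}\langle\rho(I)\rangle .
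\end{equation}
This is an isomorphism on $T^*\mc P$. Indeed, objects of the heart are just modules over $\Sym\mc H^0(\mb T_{\mc P})$, and $T_X$ surjects onto $\mc H^0(\mb T_{\mc P})|_X$.

It remains to split $\mc G_{\mc Y_+}$. The Atiyah class of $\det Q$ is a map $\mb T_{\mc Y_+}[1]\to\mc O[2]$. The cotangent complex of $\Sym(\mb T_\pi[1])$ relative to $\Sym(\pi^*\mb T_{\mc P})$ is the free module on $\mb T_{\mc Y_+}[1]$. Composing the universal derivation with the Atiyah class gives a $\Sym(\pi^*\mb T_{\mc P})$-linear endomorphism of degree $2$ and weight $-1$. It induces a map $\theta\colon\mc G_{\mc Y_+}\to\mc G_{\mc Y_+}[2]$ on $T^*\mc P$.

On a chart, $\theta$ is contraction of $\wedge^aT_Y$ with $c_1(\det Q)\in H^1(Y,\Omega^1_Y)$. Under $\omega_Y\otimes\wedge^aT_Y=\Omega_Y^{\dim Y-a}$ it becomes the product with this class. So, up to non-zero constants, it acts on \eqref{eq:gr} as the associated graded of the Lefschetz operator. As $\det Q$ is relatively ample, hard Lefschetz shows that $\theta^i\colon\mc H^{-i}\to\mc H^i$ is an isomorphism on every chart. Deligne's theorem and \eqref{eq:heart} finish the proof.
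\end{proof}

\section{Wall-crossing for Higgs sheaves}\label{sec:wall}
In this section we prove the following statement, treating the theories in turn.

\begin{theorem}\label{thm:wall}
For all $m,l,n\in\mb Z$ there is an isomorphism
\[
\mb H(\N^m(l,n))\cong\bigoplus_{I\subset[r]}\mb H\big(\N^{m-1}(l-|I|,n-m|I|)\big)\langle\rho(I)\rangle ,
\]
and $\DT(\N^m(l,n))$ has a corresponding semiorthogonal decomposition.
\end{theorem}

Tensoring with $\mc O((1-m)C)$ reduces us to $m=1$. In the notation of \S\ref{sec:conormal}, we must express $\N_{\mc Y_+}$ in terms of the $\N_{\mc Y_I}$.

\subsection{Virtual Hodge cohomology}
We have $\det\mb L_{\M_{\mc Y}}=\det\mb L_{\M}\otimes\det\mb L_\pi$. Lemma \ref{lem:cartesian}, base change and the projection formula give
\[
\psi_*K^{1/2}\cong g^*\mc G_{\mc Y}\otimes\det\mb L_{\M},
\]
with $\det\mb L_{\M}$ in weight $-\frac12\operatorname{rank}\mb T_{\M}$. By Corollary \ref{cor:open},
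\[
\mathrm R\Gamma(\N_{\mc Y},K^{1/2})\cong\mathrm R\Gamma(\Lambda^\circ,g^*\mc G_{\mc Y}\otimes\det\mb L_{\M}).
\]
Theorem \ref{thm:universal} now gives the result. Note that the splitting is chosen once on $T^*\mc P$, independently of $S$.

\subsection{Vanishing cycles}
We use two properties of the sheaves $\varphi$; see \cite[Theorem 6.9]{BBDJS} and \cite[\S\S2--4]{Ki}.
\begin{itemize}
\item If $\M'\to\M$ is smooth, the truncation of $T^*[-1]\M'$ is the base change of that of $T^*[-1]\M$. The sheaf $\varphi_{\M'}$ is the pull-back of $\varphi_{\M}$, shifted by the relative dimension.
\item Let $\M'$ be the derived zero locus of functions $f_1,\dots,f_k$ on a smooth variety $X$. Then $T^*[-1]\M'$ is the critical locus of $h=\sum y_if_i$ on $X\times\mb A^k$, and $\varphi_{\M'}=\varphi_h(\mb Q[\dim X+k])$. Here $\varphi_h$ is the perverse exact vanishing cycle functor.
\end{itemize}

\begin{lemma}\label{lem:chart}
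There is a smooth surjection $\M'\to\M$ with connected fibres such that $\M'$, as a stack over $\mc P$, is the derived zero locus of finitely many functions on a chart $X$.
\end{lemma}
\begin{proof}
For large $N$, the frames of $H^0(F(NH))$ form a $\mathrm{GL}$-torsor over $\M$ with quasi-projective truncation. Jouanolou's device gives an affine bundle over this truncation with affine total space. It lifts to a smooth morphism of derived schemes, since the obstructions lie in higher coherent cohomology of an affine scheme. So we may start with $\M'$ affine.

The complex $F_o$ on $\M'$ is then the cone of a map of vector bundles. After passing to their frame bundles, $\M'\to\mc P$ factors through some $\mb A_b$. After passing to the total space of a suitable vector bundle, the class of $\mb L_{\M'}$ in $\mathrm K_0(\M')$ is a multiple of $[\mc O]$.

Choose a closed embedding of $\M'$ in $X=\mb A_b\times\mb A^{N'}$ over $\mb A_b$. Its conormal bundle is stably free, and so is free after increasing $N'$. Lift a basis to elements $f_1,\dots,f_k$ of the fibre of $\mc O_X\to\mc O_{\M'}$. The resulting map from $\M'$ to their derived zero locus is an \'etale closed embedding. It becomes an equivalence after shrinking $X$.
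\end{proof}

Let $\Lambda'=\Lambda\times_{\M}\M'$. Since $X\to\mc P$ is smooth, the truncation of $\Lambda'$ is closed in $X\times\mb A^k$. The scheme $\M'\times_{\mc P}\mc Y$ is the zero locus of $f_1,\dots,f_k$ on the smooth variety $Y$. Over $\M'$, the map $\psi$ is the restriction of $\pi\times\mathrm{id}\colon Y\times\mb A^k\to X\times\mb A^k$ to the critical locus.

Vanishing cycles commute with proper push-forward. So the shifted pull-back to $\Lambda'$ of $G_{\mc Y}:=\psi_*\varphi_{\M_{\mc Y}}$ is
\[
\varphi_h\big(\pi_*\mb Q_Y[\dim Y]\boxtimes\mb Q_{\mb A^k}[k]\big).
\]
Exactness of $\varphi_h$ has two consequences. First, $c_1(\det Q)$ satisfies hard Lefschetz on the perverse cohomology of $G_{\mc Y_+}$, since this can be checked on $\Lambda'$. Second, Proposition \ref{prop:IC} shows that the $G_{\mc Y_I}$ are perverse, and gives isomorphisms
\[
{}^p\mc H^i(G_{\mc Y_+})\cong\bigoplus_{2\rho(I)=i}G_{\mc Y_I}
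\]
after pull-back to $\Lambda'$. These descend to $\Lambda$, because pull-back along a smooth surjection with connected fibres is fully faithful on perverse sheaves \cite[Proposition 4.2.5]{BBD}. Deligne's theorem gives $G_{\mc Y_+}\cong\bigoplus_IG_{\mc Y_I}[-2\rho(I)]$. Taking cohomology on $\Lambda^\circ$ proves the result.

\subsection{Donaldson--Thomas categories}
By \cite[Theorem 3.2]{J2}, there are fully faithful functors
\[
\Phi^I\colon\mathrm D^b_{\mathrm{coh}}(\M_{\mc Y_I})\to\mathrm D^b_{\mathrm{coh}}(\M_{\mc Y_+})
\]
whose images form a semiorthogonal decomposition. Each $\Phi^I$, and its left adjoint $\Psi^I$, is a Fourier--Mukai functor with a perfect kernel on $\M_{\mc Z}=\M\times_{\mc P}\mc Z$. Here $\mc Z$ is the incidence stack of $\mc Y_+$ and $\mc Y_I$, whose two projections are proper and quasi-smooth.

Call an object on one of these stacks \emph{negligible} if its singular support maps into $\Lambda\setminus\Lambda^\circ$. This makes sense on $\M_{\mc Z}$ too, through the map $\mb T_u\to\mb T_{\M_{\mc Z}}$. Let $f\colon\M_{\mc Z}\to\M_{\mc Y}$ be either projection. By \cite[Proposition 7.1.3 and \S8.4]{AG},
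\[
\mathrm{SS}(f^*A)\subset df^*\big(f^{-1}\mathrm{SS}(A)\big),\qquad
\mathrm{SS}(f_*A)\subset f\big((df^*)^{-1}\mathrm{SS}(A)\big).
\]
The codifferential $df^*$ commutes with the maps to $\Lambda$, because $f$ is pulled back from $\mc P$. Tensoring with a perfect complex does not enlarge singular support. Hence $\Phi^I$ and $\Psi^I$ preserve negligible objects.

By Corollary \ref{cor:open}, the quotient by negligible objects is $\DT(\N_{\mc Y})$. So the functors descend to these categories, together with their units and counits. The isomorphisms $\Psi^I\Phi^I\cong\mathrm{id}$ descend, as do the vanishings $\Psi^I\Phi^J=0$ that express semiorthogonality. The images still generate. This gives the semiorthogonal decomposition, and additivity gives the statements for Grothendieck groups and Hochschild homology. The proof of Theorem \ref{thm:wall} is complete.

\section{The Boson--Fermion correspondence and the proofs of the main theorems}\label{sec:main}
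\subsection{The affine action}
Let $\mathrm F(r)=\wedge^\bullet\mb Z^r$, with its basis $v_I$ for $I\subset[r]$. Regard $v_{\mf I}$ as $\cdots\otimes v_{I_1}\otimes v_{I_0}\otimes v_{I_{-1}}\otimes\cdots$. Let $P_{m,i}$ and $Q_{m,i}$ act on $\mf F(r)$ by contraction and multiplication with the $i$-th generator in the $m$-th factor, with the sign $(-1)^{\sum_{k>m}|I_k|}$. By Frenkel \cite{Fr}, the normally ordered sums
\begin{equation}\label{eq:currents}
e^a_{ij}=\sum_{m\in\mb Z}:\!Q_{m,i}P_{m+a,j}\!:
\end{equation}
define the level one action of $\hat{\mathrm{gl}}_r$ on each $\mf F(r)_l$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $V^m(l,n)=\mb H(\N^m(l,n))$ and $V^m=\bigoplus_{l,n}V^m(l,n)$. Theorem \ref{thm:wall} gives isomorphisms $V^m\cong\mathrm F(r)\otimes V^{m-1}$. Let $V^\infty$ be the colimit along the maps $x\mapsto v_\emptyset\otimes x$. By Proposition \ref{prop:limit}, the map $V^m(l,n)\to V^{m+1}(l,n)$ is bijective from $m=\max(n-n_{\min},0)$ on, and at that stage $V^m(l,n)=\mb H(\hat\N(l,n))$. So
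\[
V^\infty=\bigoplus_{l,n}\mb H(\hat\N(l,n)).
\]
For $m'\geq m$, define $P_{m,i}$ and $Q_{m,i}$ on $V^{m'}\cong\mathrm F(r)^{\otimes(m'-m+1)}\otimes V^{m-1}$ by the same rule as on $\mf F(r)$. They commute with the transition maps, so they act on $V^\infty$.

By \eqref{eq:vacuum}, $V^0(0,n)=\mb H(\N(n))$. By \eqref{eq:twist} and Proposition \ref{prop:gr}, $V^m(l,n)=0$ for $l>mr$. Hence, for $a\geq0$, the decomposition of $V^0(0,n)$ inside $\mathrm F(r)^{\otimes a}\otimes V^{-a}$ has only one summand. That is, each $x\in V^0(0,n)$ equals $v_{[r]}^{\otimes a}\otimes x_a$, and $x\mapsto x_a$ is a bijection onto $V^{-a}(-ar,n+\frac{a(a-1)}2r)$. Define
\begin{gather*}
\Xi\colon\mf F(r)\otimes\bigoplus_n\mb H(\N(n))\to V^\infty,\\
v_{\mf I}\otimes x\mapsto v_{I_a}\otimes\cdots\otimes v_{I_{1-a}}\otimes x_a\qquad(a\gg0).
\end{gather*}
This is independent of $a$, and it commutes with all $P_{m,i}$ and $Q_{m,i}$.

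To see that $\Xi$ is bijective, fix $(l,n)$ and $a>\max(n-n_{\min},0)$. Apply Theorem \ref{thm:wall} to $V^a(l,n)$ for $m=a,\dots,1-a$. The summands are indexed by the diagrams $\mf I$ with $I_m=\emptyset$ for $m>a$ and $I_m=[r]$ for $m\leq-a$. Write $c=c(\mf I)$ and $w=w(\mf I)$. By \eqref{eq:twist}, the summand of $\mf I$ is the twist by $\langle\rho(\mf I)\rangle$ of
\[
V^{-a}\big(l-c-ar,\ n-w+\tfrac{a(a-1)}2r\big)\cong V^0\big(l-c,\ n-w+a(l-c)\big).
\]
By Proposition \ref{prop:gr} it vanishes if $l>c$. It also vanishes if $l<c$, since the second index is then at most $n-a<n_{\min}$. If $l=c$, it is the isomorphic image under $\Xi$ of $v_{\mf I}\otimes\mb H(\N(n-w))$. Every diagram with $w\leq n-n_{\min}$ occurs, by the choice of $a$.

So $\Xi$ is bijective and \eqref{eq:graded} holds. The sums \eqref{eq:currents} therefore act on $V^\infty$, and $\Xi$ is an isomorphism of representations. The same iteration of semiorthogonal decompositions proves the last assertion.
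\end{proof}

\subsection{The Vafa--Witten invariants}
From now on $B$ is a point and $\gcd(r,c_1\cdot H)=1$. Put $H_\epsilon=p^*H-\epsilon C$.

\begin{lemma}\label{lem:epsilon}
Fix $(l,n)$. For small rational $\epsilon>0$, a Higgs sheaf of type $(l,n)$ is Gieseker semistable for $H_\epsilon$ if and only if it is slope stable for $p^*H$. It is then slope stable for $H_\epsilon$.
\end{lemma}
\begin{proof}
Fix a rational $\epsilon_0>0$ with $H_{\epsilon_0}$ ample. For an invariant saturated subsheaf $E'\subset E$ of rank $0<r'<r$, write
\[
\xi=rc_1(E')-r'c_1(E)=p^*\xi_0+aC .
\]
Then $\xi\cdot H_\epsilon=\xi_0\cdot H+a\epsilon$, and $\xi_0\cdot H$ is a non-zero integer. If there is no such subsheaf, the claim is clear. Otherwise put $f(\epsilon)=\sup_{E'}\xi\cdot H_\epsilon$. This function is finite, convex and lower semicontinuous on $[0,\epsilon_0]$, hence continuous, and $f(0)\neq0$. It suffices to bound its zeros away from $0$, uniformly in $(E,\phi)$.

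Let $f(\epsilon)=0$ with $0<\epsilon<\epsilon_0$. Since $\xi\cdot H_0$ is bounded above, a lower bound on $\xi\cdot H_\epsilon$ gives one on $\xi\cdot H_{\epsilon_0}$. So the supremum is attained, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. For a subsheaf attaining it, $\epsilon=-\xi_0\cdot H/a$ is rational and $|a|\geq1/\epsilon$. Also $E'$ and $E/E'$ are semistable Higgs sheaves for $H_\epsilon$.

By \eqref{eq:bog} on $(\hat S,H_\epsilon)$, their discriminants are bounded below uniformly in $\epsilon\leq\epsilon_0$. Then \eqref{eq:disc} gives $-\xi^2\leq A$, with $A$ independent of $(E,\phi)$ and $\epsilon$. The Hodge index theorem gives
\[
A\geq-\xi^2=a^2-\xi_0^2\geq a^2(1-\epsilon^2/H^2)\geq\epsilon^{-2}-1 .
\]
This bounds $\epsilon$ from below.
\end{proof}

\begin{lemma}\label{lem:euler}
For $\N=\N(n)$ or $\hat\N(l,n)$, the series $\sum_{a,b}(-1)^{a+b}\dim\Hdg^{a,b}(\N)\,t^a$ is the expansion in $t^{-1}$ of the refined Vafa--Witten invariant.
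\end{lemma}
\begin{proof}
Let $\M$ be $\M(n)$ or $\hat\M(l,n)$. By coprimality and Lemma \ref{lem:epsilon}, the truncation of $\N$ is a $\mu_r$-gerbe over the moduli scheme $N$ of \cite{TT}. The group $\mu_r$ acts trivially on $\mb L_{\M}$, so the sheaves below descend to $N$.

The stack $\N$ has finite stabilizers and is $(-1)$-shifted symplectic \cite{Ca}, so it is quasi-smooth. Thus $\mc O_{\N}$ has finitely many non-zero cohomology sheaves, all coherent. Their alternating sum is the equivariant virtual structure sheaf of the obstruction theory $\mb L_{\N}|_N$ \cite{CFK,Kh}. The scheme $N$ is projective over the Hitchin base, whose coordinates have positive weights. So our series is well defined, and it expands the rational function $\chi_t(N,\mc O^{\mathrm{vir}}\otimes K^{1/2})$.

This is the definition of \cite{Th}, except that the obstruction theory of \cite{TT} is used there. Both obstruction theories have the equivariant $\mathrm K$-class $[\mb L_{\M}]-t^{-1}[\mb T_{\M}]$, and the invariant depends only on this class. Indeed, virtual localization \cite{Qu} and virtual Riemann--Roch \cite{FG} express it as an integral of characteristic classes of this $\mathrm K$-class over the virtual cycle of the projective fixed locus. By Siebert's formula \cite{Si}, that cycle depends only on the fixed scheme and the fixed part of the $\mathrm K$-class.
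\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:graded} and Lemma \ref{lem:euler}, the two generating series differ by the factor
\[
\sum_{c(\mf I)=l}(-1)^{2\rho(\mf I)}q^{w(\mf I)}t^{\rho(\mf I)} .
\]
For $i\in[r]$ put $k_i=\#\{m>0:i\in I_m\}-\#\{m\leq0:i\notin I_m\}$. Then $c(\mf I)=\sum k_i$ and $\rho(\mf I)=\sum\rho_ik_i$, so the sign is $(-1)^{(r-1)l}$. For each $i$, apply Jacobi's identity
\[
\prod_{m\geq1}(1+zq^m)(1+z^{-1}q^{m-1})=\frac{\sum_{k\in\mb Z}z^kq^{k(k+1)/2}}{\prod_{m\geq1}(1-q^m)} .
\]
This gives the stated formula.
\end{proof}

\end{document}
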